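# Non-vanishing of cubic, quartic and sextic Dirichlet $L$-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell\in\{3,4,6\}$. The standard family of primitive Dirichlet characters of order $\ell$ has $\asymp Q$ members of conductor at most $Q$. We prove unconditionally that $L(1/2,\chi)\neq0$ for $\gg Q/\sqrt{\log\log Q}$ of them. The previous bound for cubic characters was $Q^{6/7-\varepsilon}$. We also show that the second moment has the conjectured order $Q\log Q$, and we evaluate the first moment with a power saving.

## 1. Introduction

Fix $\ell\in\{3,4,6\}$. Let $\mathcal F_\ell$ be the set of primitive Dirichlet characters $\chi$ whose conductor $c(\chi)>1$ is a product of distinct primes $p\equiv1\pmod\ell$, and whose component at each such prime has order exactly $\ell$. For $\ell=3$ these are all the primitive cubic characters of conductor prime to $3$. The subset $\mathcal F_\ell(Q)$ with $c(\chi)\le Q$ has $\asymp Q$ elements. Chowla's conjecture predicts that $L(1/2,\chi)$ never vanishes.

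Motivated by this conjecture, Gao and Zhao [GZ1] studied the analogous sextic Hecke family over $\mathbb Q(\sqrt{-3})$ and obtained a non-vanishing proportion $2/45$ under GRH. Over fields with enough roots of unity, a positive proportion is now known unconditionally [DFDS, CFD, DIPP].

Over $\mathbb Q$ much less is known. A rational integer $m$ has norm $m^2$ in $\mathbb Q(\zeta_\ell)$, so even the large sieve of [dF], which is expected to be optimal, loses a power of $Q$ in the second moment. The best previous results that I know of are as follows.

* Baier and Young [BY] evaluated the first moment for $\ell=3$ and deduced $\gg Q^{6/7-\varepsilon}$ non-zero central values. They bounded the second moment by $Q^{6/5+\varepsilon}$ for $\ell=3,6$.
* For $\ell=4,6$, the first moment and the resulting non-vanishing theorems require the Lindelöf hypothesis [GZ2, GZ3]. Sharper error terms are known under GRH [I].
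* Under GRH, a positive proportion is known for $\ell=3,4$ [GZ4].

The following three theorems are unconditional.

**Theorem 1.** For $\ell\in\{3,4,6\}$ and large $Q$,
$$\#\{\chi\in\mathcal F_\ell(Q):L(\tfrac12,\chi)\ne0\}\gg\frac{Q}{\sqrt{\log\log Q}}.$$

In particular, $\zeta_F(1/2)\neq0$ for a proportion $\gg(\log\log X)^{-1/2}$ of the cyclic cubic fields $F$ of discriminant at most $X$.

**Theorem 2.** For $\ell\in\{3,4,6\}$ and large $Q$,
$$\sum_{\chi\in\mathcal F_\ell(Q)}|L(\tfrac12,\chi)|^2\asymp Q\log Q.$$

**Theorem 3.** There are $c_\ell,\delta>0$ such that, for every $W\in C_c^\infty((0,\infty))$,
$$\sum_{\chi\in\mathcal F_\ell}L(\tfrac12,\chi)\,W\big(c(\chi)/Q\big)=c_\ell\,Q\int_0^\infty W(x)\,dx+O_W(Q^{1-\delta}).$$

Theorem 3 is new for $\ell=4,6$. We do not obtain a positive proportion in Theorem 1, or an asymptotic formula in Theorem 2.

**Method.** The characters are parametrized by $q\in\mathbb Z[\zeta_\ell]$. The symbol $(q/m)$ is trivial when both entries are rational. As a result, Poisson summation in $q$ returns the same family with no Gauss sums, and replacing $q$ by a rational multiple barely changes the character. Together with the functional equation, these two facts give a self-improving mean value estimate (§§3–4). The scheme of inflating a family and recursing comes from Heath-Brown [HB2] and X. Li [Li].

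This estimate leaves no room for a mollifier of length $Q^\delta$. However, the part of the approximate functional equation of length $\sqrt Q\,e^{-\Delta}$ can be twisted by polynomials of length $e^{c\Delta}$. We build a mollifier that also selects those $\chi$ for which the logarithms of the partial Euler products, read from the largest primes downward, stay above a barrier. For such $\chi$, each part needs only the portion of the mollifier that it can afford. The barrier event has probability $\asymp(\log\log Q)^{-1/2}$. The use of blocks of primes, conditioning and ballot estimates is inspired by [HRS] and [Ha].

Throughout, $C$ denotes an absolute constant that may change from line to line. We use Siegel's theorem, so implied constants are ineffective.

## 2. Preliminaries

### 2.1. Residue symbols

Let $\mathcal O=\mathbb Z[\zeta_\ell]$, with norm $N$ and different generated by $\mathfrak d=\sqrt{-3}$ or $2i$. Let $(\frac{\cdot}{\cdot})$ be the $\ell$-th power residue symbol. For $k,q\in\mathcal O$ with $(q,6)=1$, put
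$$\psi_k(m)=\Big(\frac km\Big)1_{(m,6)=1},\qquad \chi_q(m)=\Big(\frac mq\Big).$$

For a prime $p\ge5$, the map $x\mapsto(\frac xp)$ is a character of $(\mathcal O/p)^\times$ of order $\ell$, and its non-trivial powers are primitive. It is trivial on rational integers $a$. Indeed, if $p=\pi\bar\pi$ then $(\frac a{\bar\pi})=\overline{(\frac a\pi)}$, and if $p$ is inert then $p-1$ divides $(p^2-1)/\ell$. Thus
$$\Big(\frac am\Big)=1\qquad(a,m\in\mathbb Z,\ (m,6a)=1).\tag{2.1}$$

Elements congruent to $1$ modulo $144$ are $\ell$-th powers at all places above $2$ and $3$. The reciprocity law therefore gives two facts.

* If $\alpha,\beta$ are coprime and prime to $6$, then $(\frac\alpha\beta)(\frac\beta\alpha)^{-1}$ depends only on $\alpha,\beta\bmod144$.
* If $\lambda\mid6^\infty$, then $\beta\mapsto(\frac\lambda\beta)$ is a character modulo $144$.

Hence, if $k'$ is the prime-to-$6$ part of $k\neq0$, then
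$$\psi_k=\eta_k\,\chi_{k'}\tag{2.2}$$
for a Dirichlet character $\eta_k$ modulo $144$. For $(q,6)=1$, the data $\eta_q,\chi_q(-1),\chi_q(2),\chi_q(3)$ depend only on $q\bmod144$. By (2.1), they do not change when $q$ is multiplied by a rational integer prime to $6$.

Let $\mathcal Q^+=\{q:(q,6)=1\}$ and $\mathcal Q=\{q\in\mathcal Q^+:N(q)\text{ is squarefree}\}$. The non-units of $\mathcal Q$, taken up to units, correspond bijectively to $\mathcal F_\ell$ under $q\mapsto\chi_q$, and $c(\chi_q)=N(q)$.

Call $k\in\mathcal O$ *primitive* if no rational prime divides it.

**Lemma 2.1.** Uniformly in Dirichlet characters $\eta$ and $\xi$:

(a) $\sum N(k)^{-1/2}\ll1$, where the sum is over primitive $k$ with $\eta\psi_k$ principal;

(b) there are $O(K^{11/20})$ primitive $k$ with $N(k)\le K$ such that $(\eta\psi_k)^2$ is induced by $\xi$.

*Proof.* For split $p=\pi\bar\pi$, put $e_p=v_\pi(k)-v_{\bar\pi}(k)$. A primitive $k$ is determined by the $e_p$ up to $O(1)$ choices, and $N(k)\asymp\prod p^{|e_p|}$. By (2.2), condition (a) fixes every $e_p$ modulo $n=\ell$, and condition (b) fixes every $e_p$ modulo $n=\ell/(2,\ell)\ge2$.

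The sum of $p^{-\sigma|e|}$ over a class $e\bmod n$ is $1+O(p^{-n\sigma})$ for the zero class and $O(p^{-\sigma})$ for the others. So $\sum N(k)^{-\sigma}\ll1$ whenever $n\sigma>1$. Take $\sigma=1/2$ and $\sigma=11/20$ respectively. ∎

### 2.2. Quoted results

For primitive $\chi$ of conductor $c$, parity $\mathfrak a\in\{0,1\}$ and root number $\epsilon(\chi)$, the functional equation is
$$\epsilon(\chi)L(\tfrac12-z,\bar\chi)=c^z\gamma(z)L(\tfrac12+z,\chi),\qquad\gamma(z)=\pi^{-z}\frac{\Gamma(\frac14+\frac{\mathfrak a+z}2)}{\Gamma(\frac14+\frac{\mathfrak a-z}2)}.\tag{2.3}$$
Apart from textbook facts, we use four results.

**(A)** [HB1] For $\chi$ modulo $n$, we have $L(\frac12+it,\chi)\ll(n(1+|t|))^{3/16+\varepsilon}$.

**(B)** [Mo, Theorem 12.2] For $\sigma\ge4/5$ and $U\geq2$, the primitive $L$-functions of conductor at most $Y$ have in total $O((Y^2U)^{3(1-\sigma)}\log^{14}(YU))$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le U$.

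**(C)** Let $g(c)=\sum_{x\bmod c}(\frac xc)e(\operatorname{Tr}(x/(c\mathfrak d)))$. For $(c_0,6)=1$ and $0\ne\alpha\in\mathcal O$, the series
$$\sum_{c\equiv c_0\ (144)}\overline{\Big(\frac\alpha c\Big)}\,g(c)\,N(c)^{-1/2-w}$$
continues holomorphically to $\Re w\ge9/10$, and is $O((N(\alpha)(1+|w|))^C)$ there. This is a weak form of Patterson's lemma [Pa, p. 200], combined with the elementary identities that impose $(c,\alpha)=1$. See [BY, §3.3], [GZ2] and [GZ1, §2.5]. The only possible pole in $\Re w>1/2$ is at $1/2+1/\ell$.

**(D)** A random walk $(s_j)$ with independent $N(0,\frac12)$ steps satisfies, for $a\ge0$,
$$\mathbb P\big(\min_{j\le n}s_j\ge-a\big)\ll(1+a)n^{-1/2},\qquad\mathbb P\big(s_j\ge j^{1/4}\text{ for all }j\le n\big)\gg n^{-1/2}.$$
See [PP, §3]. The second estimate is stated there for $j$ beyond a constant, and Harris's inequality restores the first steps.

**Lemma 2.2.** Let $Y\ge100$, let $\xi$ have modulus at most $Y$, and let $0\le j\le4$. Then
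$$\frac{d^j}{d\tau^j}\frac1{L(1+i\tau,\xi)}\ll Y^\varepsilon(1+|\tau|)^\varepsilon.$$
The factor $Y^\varepsilon$ may be replaced by $(\log\log Y)^C$ unless $\xi$ is induced by one of $O(Y^{1/100})$ *exceptional* primitive characters. These are non-trivial and form a set closed under conjugation.

*Proof.* The first bound follows from the classical zero-free region, Siegel's theorem and Cauchy's estimates. It implies the second if $|\tau|>Y$ or if $Y$ is bounded.

In the half-plane $\Re s\ge1-1/\log\log Y$, the product of the Euler factors at primes dividing the modulus is $O(\log\log Y)$, and so is its reciprocal. So we may assume that $\xi$ is primitive. The trivial character is covered by the first bound with $Y=100$.

Put $\delta=10^{-4}$. Call a non-trivial $\xi$ exceptional if $L(s,\xi)$ has a zero with $\Re s\ge1-\delta$ and $|\Im s|\le3Y$. By (B) there are $O(Y^{1/100})$ of these. For the others, the Borel–Carathéodory theorem gives $\log L(s,\xi)\ll\log Y$ for $\Re s\ge1-\delta/2$ and $|\Im s|\le2Y$.

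Let $y=(\log Y)^{4/\delta}$. Shifting the contour in $\int\log L(s+z,\xi)\Gamma(z)y^z\,dz$ to $\Re z=-\delta/4$ gives
$$|\log L(s,\xi)|\le\sum_pp^{-\Re s}e^{-p/y}+O(1)\le\log\log\log Y+O(1)$$
for $\Re s\ge1-1/\log\log Y$ and $|\Im s|\le Y+1$. Now apply Cauchy's estimates. ∎

### 2.3. Weights and the inductive statement

A *weight of size $M>0$ and frequency $t$* is a function $\Phi$, holomorphic in $-\frac14\le\Re z\le3$, such that
$$|\Phi(z)|\ll M^{\Re z}(1+|\Im z-t|)^{-5}.$$
We always write $T=1+|t|$. Put
$$h(m)=\frac1{2\pi i}\int_{(0)}\Phi(z)m^{-z}dz\ll\min\big((M/m)^3,(m/M)^{1/4}\big),\qquad S(\chi,\Phi)=\sum_{m\geq1}\frac{\chi(m)h(m)}{\sqrt m}.$$
For non-principal $\chi$ we have $S(\chi,\Phi)=\frac1{2\pi}\int L(\frac12+i\tau,\chi)\Phi(i\tau)\,d\tau$. When $\Phi(z)=M^ze^{(z-it)^2}$, we write $S(\chi;M,t)$ for this sum.

Given $\eta$, let $\sum^*$ run over primitive $k$ with $\eta\psi_k$ non-principal. For $0<\theta\le2/5$ and $A\ge1$, consider the following statement.

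**$\mathsf B(\theta,A)$:** For every Dirichlet character $\eta$ of any modulus $b$, and all $K\ge1$, $M>0$, $t\in\mathbb R$,
$$\sideset{}{^*}\sum_{N(k)\le K}|S(\eta\psi_k;M,t)|^2\le A\,K^{1+\theta}(bT)^{3/2}.$$

By (A), the statement $\mathsf B(2/5,A_0)$ holds for some constant $A_0$. The next lemma allows the test function to depend on $k$.

**Lemma 2.3.** Assume $\mathsf B(\theta,A)$. For each $k$, let $\varphi_k(\tau)$ and $\varphi_k(\tau_1,\tau_2)$ be smooth functions. Suppose their derivatives of order at most $2$ in each variable are bounded by $(1+|\tau-t|)^{-3}$ and $\prod_i(1+|\tau_i-t|)^{-3}$ respectively. Write $\mathcal L_k(\tau)=L(\frac12+i\tau,\eta\psi_k)$. Then, for all $M,M_1,M_2>0$, both
$$\sideset{}{^*}\sum_{N(k)\le K}\Big|\int\mathcal L_k(\tau)M^{i\tau}\varphi_k\,d\tau\Big|^2\quad\text{and}\quad\sideset{}{^*}\sum_{N(k)\le K}\Big|\iint\mathcal L_k(\tau_1)\overline{\mathcal L_k(\tau_2)}M_1^{i\tau_1}M_2^{-i\tau_2}\varphi_k\,d\tau_1d\tau_2\Big|$$
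are $O(AK^{1+\theta}(bT)^{3/2})$.

*Proof.* Take $\rho\in C_c^\infty(\mathbb R)$ with $\sum_{n\in\mathbb Z}\rho(\tau-n)=1$. The Fourier transform of $\rho(\tau-n)\varphi_k(\tau)e^{(\tau-n)^2}$ at $v$ is $O((1+|n-t|)^{-3}(1+|v|)^{-2})$, uniformly in $k$. So the single integral is
$$\ll\sum_n\int\frac{|S(\eta\psi_k;Me^v,n)|}{(1+|n-t|)^3(1+|v|)^2}\,dv.$$
In the same way, the double integral is bounded by a product of two such expressions. Apply the Minkowski and Cauchy–Schwarz inequalities. ∎

## 3. Poisson summation

In §§3–4 we fix $\varepsilon=10^{-3}$. Implied constants do not depend on $\theta$ or $A$.

The form $\langle x,y\rangle=(x\bar y-\bar xy)/\mathfrak d$ is alternating and unimodular on $\mathcal O$. For $W\in C_c^\infty(\mathbb R)$, define
$$\widehat W(|y|^2)=\int_{\mathbb C}W(|x|^2)e(-\langle x,y\rangle)\,dx,$$
with the measure that gives $\mathcal O$ covolume $1$. Let $\mathbf M$ be the mean value of periodic functions of $q$, that is, the Haar integral over the profinite completion $\widehat{\mathcal O}$.

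Call $F:\mathcal O\to\mathbb C$ *admissible modulo $D\in\mathbb N$* if $|F|\le1$, $F$ is periodic modulo $D$, and $F(aq)=F(q)$ for all rational integers $a$ prime to $D$.

**Proposition 3.1.** Assume $\mathsf B(\theta,A)$, and put $\Lambda=(\log(2/\theta))^C$. Let $\eta$ have modulus $b$, and let $F$ be admissible modulo a divisor $D$ of $b$. Let $\Phi_1,\Phi_2$ be weights of sizes $M_1,M_2$ and frequency $t$. Put $f(q)=F(q)S(\eta\psi_q,\Phi_1)\overline{S(\eta\psi_q,\Phi_2)}$. Then, for $H\ge1$,
$$\sum_{q\in\mathcal O}f(q)W\Big(\frac{N(q)}H\Big)=H\widehat W(0)\,\mathbf Mf+O\bigg(\sqrt{HM_1M_2}+A\Lambda(bT)^{\frac32+\varepsilon}M_1M_2\Big(\frac{M_1^2M_2^2}H\Big)^{\frac{9\theta}8}\bigg).$$

*Proof.* **Step 1: the dual sum.** Expand $f$ as a sum over $m_1,m_2$ prime to $6b$, put $m=m_1m_2$, and apply Poisson summation modulo $Dm$. By (2.1) and admissibility, the Chinese remainder theorem introduces no twisting factors.

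The zero frequency gives the main term. The rest is $\sum_{k\neq0}\widehat F(k)\mathcal D_k$, where $|\widehat F(k)|\le1$ and
$$\mathcal D_k=H\sum_{(m_1m_2,6)=1}\frac{\eta(m_1)\bar\eta(m_2)G_k(m_1,m_2)h_1(m_1)\overline{h_2(m_2)}}{m^{3/2}}\,\widehat W\Big(\frac{N(k)H}{m^2}\Big),$$
$$G_k(m_1,m_2)=\frac1m\sum_{x\in\mathcal O/m}\psi_x(m_1)\overline{\psi_x(m_2)}\,e\Big(\frac{\langle x,k\rangle}m\Big).$$
For the same reason, $G_k$ is jointly multiplicative in $(m_1,m_2)$.

**Step 2: local factors.** Let $\xi$ be a non-trivial power of $(\frac\cdot p)$. We claim that
$$\sum_{x\in\mathcal O/p}\xi(x)e(\langle x,y\rangle/p)=p\,\xi(y).$$
If $(y,p)\ne1$, both sides vanish because $\xi$ is primitive. Otherwise replace $x$ by $axy$ and average over $a\in(\mathbb Z/p)^\times$. The sum becomes
$$\frac{\xi(y)}{p-1}\sum_x\xi(x)\big(p\,1_{p\mid\langle x,1\rangle}-1\big).$$
Now $p\mid\langle x,1\rangle$ exactly when $x$ is rational modulo $p$, so the claim follows from (2.1). For the principal character modulo $p$, the sum is a Ramanujan sum. Its modulus is at most $p$ if $p\nmid y$, and at most $p^2$ in all cases.

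Write $k=rk_0$ with $r\in\mathbb N$ and $k_0$ primitive. Let $v=v_p(r)$ and $e=e_1+e_2\ge1$. The character in $G_k(p^{e_1},p^{e_2})$ depends only on $x\bmod p$. So this quantity vanishes unless $p^{e-1}\mid k$, and in that case it equals $p^{e-2}$ times one of the sums above, with $y=k/p^{e-1}$. The character can be principal only if $e\ge2$. Therefore
$$|G_k(p^{e_1},p^{e_2})|\le p^{e-1}1_{v=e-1}+p^e1_{v\ge e\ge2},\qquad G_k(p,1)=\overline{G_k(1,p)}=\psi_k(p).\tag{3.1}$$

**Step 3: $\eta\psi_{k_0}$ principal.** Let $\kappa(m)=\#\{d:d^2\mid m\}$. By (3.1), $|G_{rk_0}(m_1,m_2)|$ is bounded by a sum of at most $\kappa(m)$ terms of the form $d\,1_{d\mid r}$. Hence
$$\sum_{r\le R}|G_{rk_0}(m_1,m_2)|\le R\,\kappa(m)\qquad(R>0).$$
Also $\sum_{m_1\le x_1,\,m_2\le x_2}\kappa(m_1m_2)\ll x_1x_2$. Since $\widehat W$ decays rapidly,
$$\sum_r|\mathcal D_{rk_0}|\ll\sqrt{\frac H{N(k_0)}}\sum_{m_1,m_2}\frac{\kappa(m)|h_1(m_1)h_2(m_2)|}{\sqrt m}\ll\sqrt{\frac{HM_1M_2}{N(k_0)}}.$$
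By Lemma 2.1(a), these $k_0$ contribute $O(\sqrt{HM_1M_2})$.

**Step 4: $\chi=\eta\psi_{k_0}$ non-principal.** Let
$$Z_k(s_1,s_2)=\sum_{(m_1m_2,6)=1}\eta(m_1)\bar\eta(m_2)G_k(m_1,m_2)m_1^{-s_1}m_2^{-s_2}.$$
At $p\nmid r$, its Euler factor is $1+\chi(p)p^{-s_1}+\bar\chi(p)p^{-s_2}$. At $p^v\|r$, the factor is $O((v+2)^2p^{3v/5})$ for $\Re s_i\ge2/5$. Hence
$$Z_k(s_1,s_2)=\frac{L(s_1,\chi)L(s_2,\bar\chi)\,U_k(s_1,s_2)}{L(2s_1,\chi^2)L(2s_2,\bar\chi^2)L(s_1+s_2,\chi\bar\chi)},\tag{3.2}$$
where $U_k$ is holomorphic and $O(r^{2/3})$ for $\Re s_i\ge2/5$.

Let $\widetilde W$ be the Mellin transform of $\widehat W$. It decays rapidly on vertical lines in $\Re w>0$. Put $\Phi_2^*(z)=\overline{\Phi_2(\bar z)}$. For $\sigma\in\{\frac12,\frac32\}$,
$$\mathcal D_k=\frac H{(2\pi i)^3}\int_{(\sigma)}\frac{\widetilde W(w)}{(N(k)H)^w}\iint Z_k(\tfrac12+z_1,\tfrac12+z_2)\,\Phi_1(z_1+2w-1)\,\Phi_2^*(z_2+2w-1)\,dz_1dz_2\,dw.$$
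Initially $\Re z_i=1$. By (3.2) we may move to $z_1=i\tau_1$ and $z_2=-i\tau_2$ without crossing a pole.

Fix $r$ and a dyadic range $K\le N(k_0)<2K$, and put $Y=288Kb$. Suppose first that $\chi^2$ is not induced by an exceptional character. By Lemma 2.2 and Cauchy's estimates, the inner double integral is one of those in Lemma 2.3, multiplied by
$$O\big((M_1M_2)^{2\sigma-1}r^{2/3}(\log\log Y)^CT^{\varepsilon}(1+|w|)^C\big).$$
Moreover $(\log\log Y)^C\ll\Lambda K^{\theta/8}b^\varepsilon$.

By Lemma 2.1(b), there are $O(Y^{1/100}K^{11/20})$ remaining $k_0$. For these we use (A) and the first bound of Lemma 2.2. This suffices because $\frac1{100}+\frac{11}{20}+\frac38<1$. Altogether, with $K^*=(M_1M_2)^2/H$,
$$\sideset{}{^*}\sum_{K\le N(k_0)<2K}|\mathcal D_{rk_0}|\ll\frac H{M_1M_2}\Big(\frac{K^*}{r^2K}\Big)^\sigma r^{2/3}A\Lambda\,K^{1+9\theta/8}(bT)^{3/2+\varepsilon}.$$
Take $\sigma=\frac12$ if $K\le K^*/r^2$, and $\sigma=\frac32$ otherwise. Since $9\theta/8\le0.45$, the sum over $K$ is bounded by a constant times the value at $K=K^*/r^2$. The sum over $r$ then converges, and gives the second error term. ∎

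## 4. The recursion

**Lemma 4.1.** Assume $\mathsf B(\theta,A)$. For $\eta$ modulo $b$, $K\geq1$, and $\Phi$ of size $M$ and frequency $t$,
$$\sum_{\substack{k\text{ primitive}\\N(k)\le K}}|S(\eta\psi_k,\Phi)|^2\ll K+(A\Lambda)^{1/2}(bT)^{3/4+\varepsilon}K^{1/2}M(1+M)^{9\theta/8}.$$

*Proof.* For $d\in\mathbb N$, the function $\Phi_d(z)=\Phi(z)d^{-z}$ is a weight of size $M/d$. Put
$$H=K+A\Lambda(bT)^{3/2+\varepsilon}M^2(1+M)^{9\theta/4}.$$
The mean of $\psi_q(m_1)\overline{\psi_q(m_2)}$ vanishes unless $m_i=mu_i^\ell$ for some integers $m,u_1,u_2$. As $\sum u^{-\ell/2}$ converges, we get $\mathbf M|S(\eta\psi_q,\Phi_d)|^2\ll1$. Proposition 3.1, with $F=1$ and $W\ge1_{[0,1]}$, gives
$$\sum_{N(q)\le H}|S(\eta\psi_q,\Phi_d)|^2\ll H\qquad\text{uniformly in }d.\tag{4.1}$$

Let $\|\cdot\|$ be the $\ell^2$ norm over primitive $k$ with $N(k)\le K$. Let $B=\sup_d\|S(\eta\psi_k,\Phi_d)\|$, which is finite. Choose $d_0$ for which this norm is at least $3B/4$. By (2.1), for $r\in\mathbb N$,
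$$S(\eta\psi_{rk},\Phi_{d_0})=\sum_{d\mid r}\frac{\mu(d)\,\eta\psi_k(d)}{\sqrt d}\,S(\eta\psi_k,\Phi_{d_0d}).$$
Call $r$ *good* if $\prod_{p\mid r}(1+p^{-1/2})\le3/2$. For good $r$, the identity gives $\|S(\eta\psi_{rk},\Phi_{d_0})\|\ge B/4$.

For every $R\ge1$ there are $\gg R$ good $r\le R$. Indeed $1$ is good, and among the integers with no prime factor below a large constant, the mean of $\sum_{p\mid r}p^{-1/2}$ is as small as we please.

The products $rk$ are distinct. Summing over good $r\le\sqrt{H/K}$ and using (4.1), we get $\sqrt{H/K}\,B^2\ll H$. So $B^2\ll\sqrt{KH}$. ∎

**Proposition 4.2.** $\mathsf B(\theta,A)$ implies $\mathsf B\big(9\theta/16,\ C(A\Lambda)^{1/2}\big)$.

*Proof.* Put
$$E=(A\Lambda)^{1/2}K^{1+9\theta/16}(bT)^{5/4+9\theta/16+\varepsilon}.$$
Since $\frac54+\frac{9\theta}{16}\le1.475$, it suffices to bound the sum in $\mathsf B$ by $O(b^{2\varepsilon}E)$. For $M\le\sqrt{KbT}$ this follows from Lemma 4.1. So let $M>\sqrt{KbT}$.

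Write $k=uk_1$, where $u$ is the product of the prime powers $\pi^e\|k$ with $e\ge2$ or $\pi\mid6b$. Let $\rho$ be the product of the primes $p\nmid6b$ that divide $N(u)$. Thus $\rho^2\mid N(u)$. Fix $u$, the class of $k_1$ modulo $144$, and a dyadic range $K_1\le N(k_1)<2K_1$ with $K_1\le K/N(u)$.

We have $\chi:=\eta\psi_k=(\eta\psi_u)\psi_{k_1}$, where $\eta\psi_u$ has modulus $b_u=144b\rho$. By (2.2), the primitive character $\chi^*$ inducing $\chi$ has a fixed parity, and its conductor is $c=c_0N(k_1)$ for a fixed $c_0\mid b_u$. Let $n$ be the product of the primes dividing $b_u$ but not $c_0$. Then $c_0n\le b_u$.

Put $\Psi_x(z)=x^z\gamma(z)e^{(z-it)^2}$. By Stirling's formula, $\Psi_x$ and $(z-it)\Psi_x$ are weights of size $xT$ and frequency $t$. By (2.3), $|S(\chi^*;M,t)|=|S(\chi^*,\Psi_{c/M})|$. Passing from $\chi$ to $\chi^*$ and back, we obtain
$$|S(\chi;M,t)|\le\sum_{d\mid n}\ \sum_{d'\mid n^\infty}(dd')^{-1/2}\,\big|S(\chi,\Psi_{cd/(d'M)})\big|.$$
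The coefficients here sum to $O(b_u^{\varepsilon/2})$.

For fixed $d,d'$, the number $x=cd/(d'M)$ lies in an interval $[x_0,2x_0]$ independent of $k_1$, and
$$x_0T\le b_uK_1T/M\ll\sqrt{KbT}\,\rho K_1/K\le\sqrt{KbT}.$$
To remove the dependence of $x$ on $k_1$, apply the inequality $\sup|f|^2\ll\int(|f|^2+|f'|^2)$ to $x^{-it}S(\chi,\Psi_x)$, as a function of $\log x$ on this interval. Then apply Lemma 4.1 to the sum over $k_1$, with the character $\eta\psi_u$. The range under consideration contributes
$$\ll b_u^\varepsilon\Big(K_1+E\rho^{7/4+\varepsilon}(K_1/K)^{3/2}\Big).$$
Summing over $K_1$ and $u$ gives
$$\ll b^\varepsilon\sum_u\Big(\frac{K\rho^\varepsilon}{N(u)}+\frac{E\rho^{7/4+2\varepsilon}}{N(u)^{3/2}}\Big)\ll b^{2\varepsilon}E,$$
because both sums over $u$ have Euler factors $1+O(p^{-5/4+2\varepsilon})$ at $p\nmid6b$. ∎

Iterating from $\mathsf B(2/5,A_0)$ gives $\mathsf B(\theta_n,A_n)$, with $\theta_n=\frac25(\frac9{16})^n$ and $A_{n+1}\le(n+2)^CA_n^{1/2}$. Hence $A_n\ll(n+2)^{2C}$. Taking $n=\lceil2\log\log Q\rceil$, we conclude that for large $Q$,
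$$\mathsf B(\theta,A)\ \text{ holds with }\ \theta\le1/\log Q\ \text{ and }\ A\Lambda\ll(\log\log Q)^C.\tag{4.2}$$

**Corollary 4.3.** Suppose that each $\varphi_q(\tau)$ and its first two derivatives are bounded by $(1+|\tau|)^{-3}$. Then, for every $M>0$,
$$\sum_{\substack{q\in\mathcal Q^+,\ N(q)\le Q\\\chi_q\text{ non-principal}}}\Big|\int L(\tfrac12+i\tau,\chi_q)M^{i\tau}\varphi_q(\tau)\,d\tau\Big|^2\ll Q(\log\log Q)^C.$$

*Proof.* Write $q=rk$ with $k$ primitive, and fix $r$ and $\eta_k$. Then $L(s,\chi_q)$ is $L(s,\bar\eta_k\psi_k)$ times a product of Euler factors at primes $p\mid6r$. On the critical line, this product and its first two derivatives are $O(r^{1/4})$. Apply Lemma 2.3 and (4.2) with $K=Q/r^2$, and sum over $r$. ∎

## 5. Twisted moments

Fix a non-zero $W\ge0$ in $C_c^\infty((0,\infty))$. The local conditions defining $\mathcal Q$ cut out a subset of $\widehat{\mathcal O}$ of measure $\varrho>0$. Put
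$$\mathbb Ef=\frac1{\varrho\,\widehat W(0)\,Q}\sum_{q\in\mathcal Q}W(N(q)/Q)f(\chi_q).$$
Let $q$ be Haar-random in that subset, put $X(m)=\chi_q(m)$, and write $\mathbf Ef$ for the expectation of $f(X)$. Define $\mathbb E^+$ and $\mathbf E^+$ in the same way from $\mathcal Q^+$. For $f\ge0$ we have $\mathbb Ef\ll\mathbb E^+f$.

By §2.1, both random models have the following properties.

* $X$ is completely multiplicative, and $(X(2),X(3)),X(5),X(7),\dots$ are independent.
* For $p\ge5$, $X(p)$ is $0$ with probability $O(1/p)$, and otherwise is uniform on the $\ell$-th roots of unity.
* The mean of $X(m)$ is non-negative, since on its support $q\mapsto\chi_q(m)$ is a group character. The mean is zero unless the prime-to-$6$ part of $m$ is an $\ell$-th power.

A *polynomial* is a finite sum $R(\chi)=\sum r(a)\chi(a)$. Since $\bar\chi(a)=\chi(a^{\ell-1})$, polynomials are closed under conjugation. Put $\|R\|=\sum|r(a)|a^{C_0}$, where $C_0$ is a sufficiently large absolute constant. This norm is submultiplicative.

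**Proposition 5.1.** There is $\delta>0$ such that the following hold for every polynomial $R$.

(i) $\mathbb E^+R=\mathbf E^+R+O(\|R\|Q^{-\delta})$.

(ii) Let $S_i=S(\chi,\Phi_i)$, where the $\Phi_i$ have frequency $0$ and sizes with $M_1M_2\le Q$. Then
$$\mathbb E^+[RS_1\bar S_2]=\mathbf E^+[RS_1\bar S_2]+O\big(\|R\|(M_1M_2/Q)^{1/2}\log Q\big).$$

(iii) $\mathbb E[R\,L(\frac12,\chi)]=\sum_mm^{-1/2}\,\mathbf E[R\,X(m)]+O(\|R\|Q^{-\delta})$.

Theorem 3 is the case $R=1$ of (iii), extended to all $W$ by linearity.

*Proof.* We may assume $R=\chi(a)$. The function $q\mapsto\chi_q(a)1_{(q,6)=1}$ is admissible modulo $144a$, so (i) follows by counting lattice points.

**Proof of (ii).** More generally, let $F$ be supported on $\mathcal Q^+$ and admissible modulo a multiple $D$ of $144$. We claim that
$$\sum_qF(q)W\Big(\frac{N(q)}Q\Big)S_1\bar S_2=Q\widehat W(0)\,\mathbf M[FS_1\bar S_2]+O\big(D^2\sqrt{QM_1M_2}\,\log Q\big).\tag{5.1}$$
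Split the sum according to $\eta_q$. In $S_i$, write $m_i=d_im_i'$ with $d_i\mid D^\infty$ and $(m_i',D)=1$. The factor $\chi_q(d_1)\bar\chi_q(d_2)$ may be absorbed in $F$, which remains admissible. Now apply Proposition 3.1 with $b=D$ and the weights $\Phi_i(z)d_i^{-z}$. Using (4.2) and $\sum_{d\mid D^\infty}d^{-1/2}\ll D^\varepsilon$, we obtain (5.1), and hence (ii).

**Root numbers.** Let $q\in\mathcal Q$. Computing $g(q)$ with rational representatives modulo $q$ shows that the Gauss sum of $\chi_q$ is
$$\tau(\chi_q)=\Big(\frac{\bar q}q\Big)\overline{\Big(\frac{\mathfrak d}q\Big)}g(q).$$
We claim that $(\frac{\bar q}q)$ depends only on $q\bmod144$. We can choose $\lambda$, depending only on this class, so that the following integer $n$ is prime to $6$:

* $n=\frac12\operatorname{Tr}(\lambda\bar q)$ with $\lambda=1\pm i$, if $\ell=4$;
* $n=\operatorname{Tr}(\lambda\bar q)$ with $\lambda$ a unit, otherwise.

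We have $\lambda\bar q\equiv\operatorname{Tr}(\lambda\bar q)\pmod q$. By reciprocity, $(\frac{\bar q}q)$ therefore equals $(\frac qn)$ up to a factor depending only on the class. Modulo $n$, the element $2\bar\lambda q$ is a rational multiple of $\mathfrak d$. So $(\frac qn)=(\frac{\mathfrak d}n)(\frac{2\bar\lambda}n)^{-1}$ by (2.1), and the claim follows.

Thus, on each class $q_0$ modulo $144$, the root number $\epsilon(\chi_q)$ is a constant times $g(q)/\sqrt{N(q)}$. The sum $g(q)$ vanishes unless $q$ is squarefree, so only primitivity remains to be imposed. We detect it by $\sum_{d\mid q}\mu(d)$, with $d$ rational.

Writing $q=dc$, we have $g(dc)=g(d)g(c)(\frac dc)(\frac cd)$. For fixed $d$, the last two symbols agree up to a constant. Apply (C) when $d$ is at most a small power of $Q$, and the trivial bound $O(Q/d^2)$ otherwise. This gives absolute constants $C_1,\delta_1>0$ such that, for $\alpha\in\mathbb N$ and $\Re z$ fixed,
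$$\sum_{\substack{q\in\mathcal Q\\q\equiv q_0\,(144)}}\epsilon(\chi_q)\bar\chi_q(\alpha)W\Big(\frac{N(q)}Q\Big)\Big(\frac{N(q)}Q\Big)^z\ll(\alpha(1+|z|))^{C_1}Q^{1-\delta_1}.\tag{5.2}$$

**Proof of (iii).** Let $V$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with Mellin transform $\widetilde V$. Put $\sigma=C_1+1$ and $Z=Q^{1-\delta_1/(2\sigma)}$. A contour shift and (2.3) give
$$L(\tfrac12,\chi)=\sum_m\frac{\chi(m)}{\sqrt m}V\Big(\frac mZ\Big)-\frac{\epsilon(\chi)}{2\pi i}\int_{(\sigma)}\Big(\frac{c(\chi)}Z\Big)^z\gamma(z)L(\tfrac12+z,\bar\chi)\widetilde V(-z)\,dz.$$
By (5.2) with $\alpha=ma^{\ell-1}$, the integral contributes $O(a^CQ^{-\delta_1/2})$ to (iii).

Split the first sum smoothly into $O(\log Q)$ dyadic pieces $S=S(\chi,\Phi)$, of frequency $0$ and size at most $Z$. On $\mathcal Q^+$, write $1_{\mathcal Q}(q)=\sum_{d^2\mid N(q)}\mu(d)$. Let $D_0$ be a small power of $Q$.

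For $d\le D_0$, apply (5.1) with $D=144ad^2$. Take $h_2$ to be a bump function at $m=1$, so that $S_2=1$. After normalization, the total error is $O(a^2D_0^5(Z/Q)^{1/2}\log^2Q)$.

The sum over $d>D_0$ is $O(Q^\varepsilon)$, and it is non-zero for only $O(Q^{1+\varepsilon}/D_0)$ values of $q$. By Cauchy–Schwarz and Corollary 4.3, the non-principal $\chi_q$ contribute $O(Q^{2\varepsilon}D_0^{-1/2})$. By Lemma 2.1(a), $\chi_q$ is principal for $O(Q^{1/2})$ values of $q$, and these contribute $O(Q^\varepsilon(Z/Q)^{1/2})$.

The main term involves only those $m$ for which the prime-to-$6$ part of $am$ is an $\ell$-th power. Over such $m$ we have $\sum m^{-2/5}\ll1$. So restoring the terms $d>D_0$ and removing $V$ costs $O(D_0^{-1/2}+Z^{-1/10})$. Taking the exponent of $D_0$ small, and then $\varepsilon$ small, proves (iii). ∎

## 6. Decomposition of the central value

From now on $W$ is supported in $(\frac12,1)$. Let $j_0$ be a large constant integer, and put
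$$J=\lfloor\log\log Q\rfloor-j_0,\qquad y_j=Q^{e^{-j}},\qquad\Delta_j=j^{53}\log y_j\qquad(j_0\le j\le J).$$
Then $2\le\Delta_{j-1}/\Delta_j\le e$ and $e^{j_0}\le\log y_J<e^{j_0+1}$. In this section implied constants may depend on $j_0$, but exponents do not.

Fix a smooth real function $\nu$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
$$V_j(v)=\nu\Big(\frac{\frac12\log Q-v}{\Delta_j}\Big),\qquad U_{j_0}(v)=V_{j_0}(v)\,\nu\Big(2+\frac v{\log Q}\Big),\qquad U_j=V_j-V_{j-1}\quad(j>j_0),$$
$$L_j(\chi)=\sum_m\frac{\chi(m)}{\sqrt m}U_j(\log m).$$
The function $U_j$ is supported on an interval of length $O(\Delta_j)$ to the left of $\frac12\log Q-\Delta_j$, and $U_j^{(n)}\ll_n\Delta_j^{-n}$.

**Lemma 6.1.** We have $|L(\frac12,\chi)|\le2\sum_{j=j_0}^J|L_j|+|L_*|$, where $\mathbb E|L_*|^2\ll J^{C_2}$ for an absolute constant $C_2$.

*Proof.* Let $\Sigma=\sum_jL_j=\sum_m\chi(m)m^{-1/2}V_J(\log m)$, and define $L_*=L(\frac12,\chi)-\Sigma-\epsilon(\chi)\bar\Sigma$. Put $\omega(\tau)=\int\nu'(x)e^{-i\tau x\Delta_J}dx$. Mellin inversion gives
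$$\Sigma=\tfrac12L(\tfrac12,\chi)+\frac1{2\pi i}\,\mathrm{p.v.}\!\int L(\tfrac12+i\tau,\chi)Q^{i\tau/2}\omega(\tau)\frac{d\tau}\tau.$$
Conjugating and using (2.3), we get
$$L_*=\frac1{2\pi i}\int L(\tfrac12+i\tau,\chi)Q^{i\tau/2}\,\frac{(c(\chi)/Q)^{i\tau}\gamma(i\tau)\omega(-\tau)-\omega(\tau)}\tau\,d\tau.$$
The fraction is smooth. Since $c(\chi)\asymp Q$, the fraction and its first two derivatives are $O(\Delta_J^3(1+|\tau|)^{-3})$. Apply Corollary 4.3, noting that $\Delta_J\ll J^{53}$. ∎

Splitting $L_j$ dyadically and applying Proposition 5.1(ii) gives
$$\mathbb E^+[|L_j|^2R]=\mathbf E^+[|L_j|^2R]+O(1/\log Q)\qquad\text{if }\ \log\|R\|\le\Delta_j/2.\tag{6.1}$$
Indeed, the error is $O(\|R\|e^{-\Delta_j}\log^3Q)$, and $\Delta_j\ge J^{53}$.

**Lemma 6.2.** Let $\mathcal E_j(t)=\prod_{p\le y_j}(1-X(p)p^{-1/2-it})^{-1}$. For every fixed $n$,
$$\mathbf E^+\big[|L_j|^2\,\big|\,X(p),\,p\le y_j\big]\ll j^{53}\int|\mathcal E_j(t)|^2\frac{\Delta_j\,dt}{(1+\Delta_j|t|)^n}.$$

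*Proof.* Put $y=y_j$. Call an integer *rough* if it has no prime factor $\le y$. Then
$$L_j=\sum_{m\text{ rough}}\frac{X(m)}{\sqrt m}f(\log m),\qquad f(v)=\sum_{a\ y\text{-smooth}}\frac{X(a)}{\sqrt a}U_j(v+\log a).$$
By orthogonality, as in Lemma 4.1, the conditional expectation is $\ll\sup_{v_0}\sum_{m\text{ rough}}|f(v_0+\log m)|^2/m$.

The sum of $1/m$ over rough $m\in[x,xy]$ is $O(1)$. To see this, multiply it by $\sum_{a\le y}1/a$ and note that the products $am$ are distinct and lie in $[x,xy^2]$. Sobolev's inequality on intervals of length $\log y$ now gives the bound
$$\frac1{\log y}\int\big(|f|^2+(\log y)^2|f'|^2\big)\,dv.$$
Finally, $\int f(v)e^{itv}dv=\mathcal E_j(t)\int U_j(v)e^{itv}dv\ll|\mathcal E_j(t)|\,\Delta_j(1+\Delta_j|t|)^{-n}$ for every $n$. Apply Plancherel's theorem. ∎

**Proof of Theorem 2.** We have $\mathbf E^+|\mathcal E_j(t)|^2\ll\log y_j$. So (6.1) and Lemma 6.2 give $\mathbb E|L_j|^2\ll\Delta_j$. Lemma 6.1 and Minkowski's inequality then give $\mathbb E|L(\frac12,\chi)|^2\ll\log Q$. Summing over a geometric sequence of values of $Q$ proves the upper bound.

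For the lower bound, let $R=\sum_{a\le Q^{\delta'}}\bar\chi(a)a^{-1/2}$, with $\delta'>0$ small. By Proposition 5.1(i), $\mathbb E|R|^2\ll\log Q$. All terms of the main term in Proposition 5.1(iii) are non-negative, so
$$|\mathbb E[R\,L(\tfrac12,\chi)]|\ge\sum_{a\le Q^{\delta'}}\frac{\mathbf E|X(a)|^2}a-o(1)\gg\log Q.$$
The Cauchy–Schwarz inequality completes the proof. ∎

## 7. Proof of Theorem 1

In §§7.1–7.2, implied constants are independent of $j_0$. The symbol $\|\cdot\|_n$ denotes the $L^n$ norm in either random model.

### 7.1. Blocks of primes

For $j_0<i\le J$, put
$$P_i=\sum_{y_i<p\le y_{i-1}}\frac{\chi(p)}{\sqrt p},\qquad E_i(t)=\prod_{y_i<p\le y_{i-1}}\big(1-\chi(p)p^{-1/2-\mathrm it}\big)^{-1},\qquad\varepsilon_i=i^{-2}+(\log y_i)^{-1/2}.$$
Note that $\sum_i\varepsilon_i\ll1/j_0$.

In the models, different blocks are independent, and $\sum1/p=1+O(1/\log y_i)$ over each block. By Hoeffding's inequality the $P_i$ are uniformly subgaussian, so $\|P_i\|_n\ll\sqrt n$.

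Similarly, $\log E_i(t)-P_i$ is a sum of independent terms of size $O(|p^{\mathrm it}-1|p^{-1/2}+p^{-1})$ and mean $O(p^{-3/2})$. Hence
$$\|E_i(t)e^{-P_i}-1\|_8\ll\varepsilon_i+\min(1,|t|\log y_i).\tag{7.1}$$

Call a smooth function $g:\mathbb R^n\to(0,\infty)$ *tame* if every first partial derivative of $\log g$ is bounded by $4$ in modulus. Let $\mathcal N(g)$ be its mean at independent $N(0,\frac12)$ variables. In one variable, $\mathcal N(g)\asymp g(0)$.

Since $\ell>2$, the variable $X(p)^2$ has mean zero, so $\Re P_i$ has variance $\frac12+O(1/\log y_i)$. By the Berry–Esseen theorem and the tail bound, its distribution function differs from that of $N(0,\frac12)$ at $x$ by $O(\min(1/\log y_i,e^{-x^2/4}))$. Integration by parts shows that, for tame $g$,
$$\text{the mean of }g(\Re P_i)\text{ is }(1+O(\varepsilon_i))\,\mathcal N(g).\tag{7.2}$$

The next lemma turns functions of $P_i$ into short polynomials while preserving positivity.

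**Lemma 7.1.** There are kernels $\mathsf k_i(z,u)\ge0$, for $z\in\mathbb C$ and $|u|\le\log i$, with the following properties.

(a) $\mathsf k_i(P_i,u)$ is a polynomial in the sense of §5, and $\log\|\mathsf k_i(P_i,u)\|\le Ci^{51}\log y_i$.

(b) Put $\mathcal K_ig=\int_{|u|\le\log i}g(u)\,\mathsf k_i(P_i,u)\,d^2u$. If $|g(u)|+|\nabla g(u)|\ll e^{6|u|}$, then $\|\mathcal K_ig-g(P_i)\|_8\ll i^{-2}$.

*Proof.* Fix a real Lipschitz function $\phi$, supported in $[-1,1]$, with $\int\phi^2=1$. Put $\phi_i(x)=i\phi(i^2x)$, $n=i^{50}$ and $\rho=i^{26}$.

By Jackson's theorem, there is a real polynomial $s$ of degree at most $n$ such that $|s-\phi_i|\ll i^3\rho/n=i^{-21}$ on $[-\rho,\rho]$. Outside this interval, Chebyshev's growth bound gives $|s(x)|\ll i(2|x|/\rho)^n$. Define
$$\mathsf k_i(z,u)=s(\Re(z-u))^2\,s(\Im(z-u))^2.$$
Since $s\ll i$ on $[-1,1]$, the moduli of its coefficients sum to $O(iC^n)$. Also $\|P_i\|,\|\bar P_i\|\le y_i^C$. This proves (a).

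Let $x$ be the real or imaginary part of $P_i-u$. Then $\|x\|_{32n}\ll\sqrt n=\rho/i$, and so $\|s(x)-\phi_i(x)\|_{32}\ll i^{-21}$. Put $\mathsf k^0(z)=\phi_i(\Re z)^2\phi_i(\Im z)^2$. By Hölder's inequality,
$$\|\mathsf k_i(P_i,u)-\mathsf k^0(P_i-u)\|_8\ll i^{-18}.$$
Integrating this error against $g$ costs $O(i^{-12}\log^2i)$.

Finally, $\mathsf k^0$ is a probability density supported in $|z|\le2i^{-2}$. Thus
$$\int_{|u|\le\log i}g(u)\,\mathsf k^0(P_i-u)\,d^2u=g(P_i)+O\big(e^{6|P_i|}(i^{-2}+1_{|P_i|>\log i-1})\big).$$
As $P_i$ is subgaussian, this error has $L^8$ norm $O(i^{-2})$. ∎

### 7.2. Comparison with a Gaussian walk

Let $\lambda(u)$ be one of $1$, $e^{-u}$, $e^{-\Re u}$, $e^{-2\Re u}$. Let $Y$ be a random variable depending only on block $i$, with $\|Y\|_2\ll1$. In either model, define a complex measure on $\mathbb R$ by
$$\mu_i[Y,\lambda](g)=\text{the mean of }\ Y\cdot\mathcal K_i\big(\lambda(u)g(\Re u)\big).$$
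Lemma 7.1(b) and (7.2) give, for tame $g$,
$$\mu_i[Y,\lambda](g)=\Big(1+O\big(\varepsilon_i+\|Y\lambda(P_i)-1\|_2\big)\Big)\mathcal N(g).\tag{7.3}$$

These estimates can be multiplied together. Suppose that $|\mu_i|\le\mu_i^\sharp$ as measures, and that $\mu_i(g)$ and $\mu_i^\sharp(g)$ are both within $\delta_i\mathcal N(g)$ of $\mathcal N(g)$ for every tame $g$. Then, for tame $g$ in several variables,
$$\Big|\Big(\bigotimes_i\mu_i\Big)(g)-\mathcal N(g)\Big|\le\Big(\prod_i(1+\delta_i)-1\Big)\mathcal N(g).\tag{7.4}$$
To see this, replace the Gaussian measure by $\mu_i$ in one variable at a time. Integration against a positive measure preserves tameness in the other variables. So the $i$-th replacement costs at most $\delta_i\prod_{i'<i}(1+\delta_{i'})\,\mathcal N(g)$.

For a function $g$ of $(u_i)_{j<i\le J}$, put
$$\mathcal K_{>j}\,g=\int g(u)\prod_{i>j}\mathsf k_i(P_i,u_i)\,d^2u_i,\qquad\mathcal K=\mathcal K_{>j_0},$$
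where each $u_i$ ranges over $|u_i|\le\log i$. If $|g|\le\prod_{i>j}i^2$ on this domain, then Lemma 7.1(a) gives
$$\log\|\mathcal K_{>j}\,g\|\le C\sum_{i>j}i^{51}\log y_i\ll\Delta_j/j^2.\tag{7.5}$$
For large $j_0$, this bound is below $\Delta_j/2$, and also below $\frac{\delta}{10}\log Q$, with $\delta$ as in Proposition 5.1.

### 7.3. The mollifier

Put $\beta=30+C_2$. For $j_0\le j\le J$, let $s_j=\sum_{j_0<i\le j}\Re u_i$, and define
$$\Omega=\sum_{j=j_0}^Jj^\beta e^{-s_j},\qquad\Omega_j=\sum_{j'=j}^Je^{-(s_{j'}-s_j)},\qquad F_j=\frac{e^{-2(s_J-s_j)}}{\Omega_j}.$$
Both $\Omega$ and $\Omega_j$ are at least $1$. The function $F_j$ depends only on the $u_i$ with $i>j$, and $F_J=1$. Our mollifier is the polynomial
$$\mathcal M=\mathcal K\Big(\Omega^{-2}\exp\Big(-\sum_iu_i\Big)\Big).$$

The functions $\Omega^{-2}$, $\Omega^{-4}$ and $\Omega_j^{-1}$ are tame in the variables $\Re u_i$. We have $\Omega_j^{-1}\le\exp(\min_{j'\ge j}(s_{j'}-s_j))$ and $\Omega\ge\Omega_{j_0}$. Also $\Omega\ll_{j_0}1$ if $s_j\ge(j-j_0)^{1/4}$ for all $j$. So (D) gives
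$$\mathcal N(\Omega_j^{-1})\ll(J-j+1)^{-1/2}\le jJ^{-1/2},\qquad\mathcal N(\Omega^{-4})\ll J^{-1/2},\qquad\mathcal N(\Omega^{-2})\gg_{j_0}J^{-1/2}.\tag{7.6}$$

**Step 1: the first moment.** By Proposition 5.1(iii), (7.5) and independence,
$$\mathbb E[\mathcal M\,L(\tfrac12,\chi)]=\kappa_0\,\Big(\bigotimes_i\mu_i[E_i(0),e^{-u}]\Big)(\Omega^{-2})+O(Q^{-\delta/2}).$$
Here $\kappa_0\ge1$ is the sum of $m^{-1/2}\mathbf EX(m)$ over those $m$ with no prime factor in any block.

The measure $\mu_i[E_i(0),e^{-u}]$ is dominated by $\mu_i[|E_i(0)|,e^{-\Re u}]$. By (7.1) and (7.3), we may apply (7.4) with $\delta_i\ll\varepsilon_i$. So the main term is $\kappa_0(1+O(1/j_0))\mathcal N(\Omega^{-2})$, with an absolute implied constant.

We now fix $j_0$ sufficiently large, and allow constants to depend on it. By (7.6),
$$|\mathbb E[\mathcal M\,L(\tfrac12,\chi)]|\gg J^{-1/2}.\tag{7.7}$$

**Step 2: a majorant for each scale.** For every $j$ we have $\Omega\ge j^\beta e^{-s_j}\Omega_j\ge j^\beta e^{-s_j}\Omega_j^{1/2}$. Therefore
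$$e^{-s_J}\Omega^{-2}\le j^{-\beta}F_j^{1/2}\Omega^{-1}.$$
Put $m_i=\mathcal K_i1$. The kernels are non-negative, so Hölder's inequality gives, for every $\chi$,
$$|\mathcal M|\le j^{-\beta}(\mathcal KF_j)^{1/2}(\mathcal K\Omega^{-4})^{1/4}(\mathcal K1)^{1/4}=j^{-\beta}(\mathcal K_{>j}F_j)^{1/2}R_j^{1/4},\tag{7.8}$$
where
$$R_j=\prod_{i\le j}m_i^3\,\prod_{i>j}m_i\cdot\mathcal K\Omega^{-4}.$$
The point of (7.8) is that $\mathcal K_{>j}F_j$ is short enough to be paired with $|L_j|^2$.

**Step 3: the mean of $R_j$.** As in (7.5), $\|R_j\|\le Q^{\delta/2}$. Lemma 7.1(b) gives $\|m_i-1\|_8\ll i^{-2}$. Apply (7.3) and (7.4) to the measures $\mu_i[m_i^3,1]$ for $i\le j$ and $\mu_i[m_i,1]$ for $i>j$. With Proposition 5.1(i) and (7.6), this gives
$$\mathbb ER_j\ll\mathbf E^+R_j+Q^{-\delta/2}\ll J^{-1/2}.\tag{7.9}$$

**Step 4: the mean of $|L_j|^2\mathcal K_{>j}F_j$.** The primes $p\le y_J$ contribute a bounded factor to $\mathcal E_j(t)$. Apply (7.1), (7.3) and (7.4) to the measures $\mu_i[|E_i(t)|^2,e^{-2\Re u}]$ for $i>j$. This gives
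$$\mathbf E^+\big[|\mathcal E_j(t)|^2\,\mathcal K_{>j}F_j\big]\ll\mathcal N(\Omega_j^{-1})\exp\Big(C\sum_{i>j}\min(1,|t|\log y_i)\Big)\ll\frac{j\,(2+|t|\log y_j)^C}{\sqrt J}.$$
The polynomial $\mathcal K_{>j}F_j$ is non-negative and depends only on primes $p\le y_j$. So (6.1), (7.5) and Lemma 6.2, with $n$ large, give
$$\mathbb E\big[|L_j|^2\,\mathcal K_{>j}F_j\big]\ll j^{54}J^{-1/2}.\tag{7.10}$$

**Step 5: conclusion.** Let $\mathbf 1$ be the indicator of the event $L(\frac12,\chi)\ne0$, and put $\mathcal P=\mathbb E\mathbf 1$. By (7.8)–(7.10) and Hölder's inequality,
$$\mathbb E\big[\mathbf 1\,|L_j\mathcal M|\big]\le j^{-\beta}\big(\mathbb E[|L_j|^2\mathcal K_{>j}F_j]\big)^{1/2}(\mathbb ER_j)^{1/4}\,\mathcal P^{1/4}\ll j^{27-\beta}J^{-3/8}\mathcal P^{1/4}.$$
In the same way, (7.8) with $j=J$ and Lemma 6.1 give
$$\mathbb E\big[\mathbf 1\,|L_*\mathcal M|\big]\ll J^{C_2/2-\beta}\,\mathcal P^{1/4}.$$
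Summing these bounds and using Lemma 6.1 and (7.7), we obtain
$$J^{-1/2}\ll J^{-3/8}\,\mathcal P^{1/4}.$$
Hence $\mathcal P\gg J^{-1/2}\gg(\log\log Q)^{-1/2}$. Since $W$ is bounded and supported in $(\frac12,1)$, Theorem 1 follows. ∎
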